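\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\OO}{\mathscr O}
\newcommand{\EE}{\mathscr E}
\newcommand{\HH}{\mathscr H}
\newcommand{\KK}{\mathscr K}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[Stable birational types of conic bundles]{The stable birational type of a very general conic bundle over projective space}
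\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Auel, B\"ohning, von Bothmer and Pirutka proved that a very general conic bundle of graded-free type $(7,1,1)$ over $\P^3$ is not stably rational. We show that it is not stably birational to any variety of smaller dimension, nor to any non-isomorphic smooth member of its family. More generally, consider a very general conic bundle of graded-free type over $\P^n$, $n\ge3$, with no constant section and with discriminant of degree at least $2n+1$. We prove that its vanishing cohomology occurs in every smooth projective variety stably birational to it. The proof specializes correspondences to the double locus of a semistable degeneration. Using anisotropic quadrics, we also obtain the statement on dimensions for all $n\ge 3$ once the discriminant has degree at least $13$.
\end{abstract}

\maketitle

\section{Introduction}

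Once the very general member of a family of rationally connected varieties is known not to be stably rational, two finer classification problems arise. Can it be stably birational to a variety of smaller dimension? Can it be stably birational to another member of the family? Conic bundles are a good testing ground, since their stable irrationality has been studied ever since \cite{AM}. Over rational surfaces it was established in great generality in \cite{HKT}. Over $\P^3$, it was proved in \cite{HPT} for divisors of bidegree $(2,2)$ in $\P^2\times\P^3$, and in \cite{ABBP} for the family in the Theorem below. Abban and Okada \cite{AO} then treated conic bundles in split $\P^2$-bundles over $\P^n$ whose anticanonical class is not ample.

Much less is known about the finer problems. Degeneration arguments can show that the stable birational type is not constant in a family \cite{Sh}, \cite{NO}. Recently, Voisin \cite{V26} proved that a very general cubic or quartic threefold is determined within its family by its stable birational type. Her argument requires the absence of a \emph{cohomological} decomposition of the diagonal. This is strictly stronger than the Chow-theoretic conclusion of the usual degeneration method \cite{Ot}, and for this reason her results in dimension at least four are conditional.

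In this article we establish the required cohomological statement for conic bundles. The main theorem of \cite{ABBP} is then strengthened as follows.

\begin{theorem*}
Let $Y\to\P^3$ be a very general complex conic bundle given by a symmetric matrix of forms of degrees
\[
\begin{pmatrix}7&4&4\\4&1&1\\4&1&1\end{pmatrix}.
\]
Then $Y$ is not stably birational to any variety of dimension at most $3$. Every smooth conic bundle with the same degrees that is stably birational to $Y$ is isomorphic to $Y$.
\end{theorem*}

For the general statement, say that a conic bundle has \emph{type} $(d_1,d_2,d_3)$ if it is given by a graded symmetric matrix whose diagonal entries have degrees $d_1\ge d_2\ge d_3\ge0$. Its discriminant has degree $d=d_1+d_2+d_3$. If $d_2=0$, there is a constant section and the total space is rational. We write $H(Y)$ for the vanishing part of the middle rational cohomology (Definition~\ref{dType}).

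\begin{theorem}\label{tMain}
Let $n\ge3$, and let $Y\to\P^n$ be very general of type $(d_1,d_2,d_3)$ with $d_2>0$.
\begin{itemize}
\item[a)] If $d\ge2n+1$, then $Y$ has no cohomological decomposition of the diagonal. The Hodge structure $H(Y)$ is nonzero and embeds in $H^{n+1}(Y',\Q)$ for every smooth projective $Y'$ stably birational to $Y$.
\item[b)] If $d\ge2n+1$ and $d_3>0$, then up to isomorphism at most countably many smooth conic bundles of the same type are stably birational to $Y$. If moreover $d_2=d_3=1$, then $Y$ is the only one.
\item[c)] If $d\ge\min(2n+1,13)$, or if $d_1\ge7$, then $Y$ is not stably birational to any variety of dimension at most $n$.
\end{itemize}
\end{theorem}

Over $\P^3$, the types $(1,1,1)$ and $(2,2,0)$ are rational. Apart from rational families, parts a) and c) therefore miss only $(2,2,2)$, $(4,2,0)$ and $(3,1,1)$. The last of these is the family of cubic fourfolds. Our method does not reach these three types. We also do not know whether the uniqueness in b) holds without the assumption $d_2=d_3=1$.

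The article is arranged as follows.

In Section~\ref{sDegenerations}, we collect the facts we need on vanishing cohomology and construct degenerations of conic bundles into two components.

In Section~\ref{sDouble}, we show that a correspondence supported over a divisor induces one of the same kind on the double locus of such a degeneration, acting by the same scalar. Strata of degenerations were used to obstruct stable rationality in \cite{NS}, \cite{NO}, and Chow decompositions of the diagonal in \cite{PS}. The action of correspondences on the weight spectral sequence was studied in \cite{Sa}. We need to keep track of integrality and of supports, and we give a direct argument.

In Section~\ref{sFirst}, we prove a) by induction on $n$. The induction starts from the theorems of Voisin \cite{V15} and of Engel, de Gaay Fortman and Schreieder \cite{EGFS} on threefolds. The passage from correspondences to Hodge structures follows \cite{V26}.

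In Section~\ref{sTorelli}, we prove b). As in \cite{V26}, we use a variational Torelli theorem. Ours is obtained by Donagi's symmetrizer method \cite{Do}, which was extended to certain weighted hypersurfaces in \cite{DT}.

In Section~\ref{sSecond}, we complete the proof of c). In the spirit of \cite{Ko}, we exhibit a component of a special fiber that cannot come from a variety of smaller dimension. It is a quadric bundle over a non-uniruled base. Subforms of generic Pfister forms enter as in \cite{Sch}. For stable irrationality of hypersurfaces, a degree bound independent of the dimension was found in \cite{Ho}.

\medskip

\textbf{Conventions.} We work over $\C$. Cycles have integer coefficients, and cohomology has rational coefficients unless indicated otherwise. A smooth projective variety $X$ has a cohomological decomposition of the diagonal if $[\Delta_X]-[X\times x]$ is the class, in integral cohomology, of a cycle supported on $D\times X$ with $D\subsetneq X$ closed. A family over a pointed curve is semistable if its total space is smooth and its central fiber is a reduced simple normal crossing divisor. For $n\ge6$ and $d_3>0$, the matrix vanishes somewhere on $\P^n$, so $Y\to\P^n$ is not flat; we still call it a conic bundle.

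\section{Vanishing cohomology and degenerations of conic bundles}\label{sDegenerations}

\begin{definition}\label{dType}
Let $n\ge2$. Let $d_1\ge d_2\ge d_3\ge0$ be integers of the same parity with $d_1\ge2$ and $d_2>0$, and put $d_{ij}=(d_i+d_j)/2$. Let $P\to\P^n$ be the $\P^2$-bundle with Cox ring
\[
\C[x_0,\dots,x_n,y_1,y_2,y_3],\qquad \deg x_i=(1,0),\quad \deg y_i=(-d_i/2,1).
\]
Put $L=\OO(0,2)$ and $V=H^0(P,L)$. A \emph{conic bundle of (graded-free) type $(d_1,d_2,d_3)$} is the zero locus $Y=Y_F\subset P$ of a section
\[
F=\sum_{i,j}a_{ij}(x)y_iy_j\in V,\qquad a_{ij}=a_{ji},\quad \deg a_{ij}=d_{ij}.
\]
If $Y$ is smooth, its \emph{vanishing cohomology} $H(Y)\subset H^{n+1}(Y)$ is the orthogonal of the image of $H^{n+1}(P)$.
\end{definition}

\begin{lemma}\label{lLefschetz}
The intersection form on $H(Y)$ is nondegenerate. The space $H(Y)$ is spanned by the vanishing cycles of nodal degenerations, and these are conjugate up to sign under monodromy. If the monodromy group contains a nontrivial unipotent element, then for very general $Y$ every endomorphism of the Hodge structure $H(Y)$ is a scalar.
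\end{lemma}

\begin{proof}
If $d_3>0$, then $L$ is very ample, and we put $V^\circ=V$. If $d_3=0$, then $|L|$ contracts the section $y_1=y_2=0$ to a point and embeds its complement. In that case we put $V^\circ=\{a_{33}=1\}$. Its members avoid the section, and they include all smooth $Y$.

The pairs $(F,p)$ with $F\in V^\circ$ and $p$ a singular point of $Y_F$ form an irreducible variety of dimension $\dim V^\circ-1$. An ordinary double point occurs, namely $x_1^2+\dots+x_n^2+y_2^2+y_3^2=0$ in the chart $x_0=y_1=1$. By biduality, the singular members thus form an irreducible hypersurface in the affine space $V^\circ$, and the general one has a single node. So the monodromy is generated by mutually conjugate Picard--Lefschetz transformations, and the invariant classes are those orthogonal to the vanishing cycles.

The universal hypersurface in $P\times|L|$ is a projective bundle over $P$. By the global invariant cycle theorem, the invariant classes are therefore those coming from $P$. By semisimplicity of the monodromy, the intersection form is nondegenerate on them. This proves the first two assertions.

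By \cite[\S4.4]{De}, the monodromy group on $H(Y)$ is finite or Zariski dense in the symplectic or orthogonal group. If it contains a nontrivial unipotent element, all its subgroups of finite index act absolutely irreducibly. One such subgroup commutes with the Hodge endomorphisms of a very general fiber.
\end{proof}

\begin{construction}\label{cDeg}
Let $B\subset\P^n$ be a smooth complete intersection of $c\ge2$ forms $s_1,\dots,s_c$ of degree $e$. Choose integers $e_1,e_2,e_3\ge0$ of the same parity with $e\,e_i\le d_i$, and put $e_{ij}=(e_i+e_j)/2$. Let $\mathcal B$ be the blowup of $\P^n\times\A^1$ along $B\times0$. Its fiber over $t=0$ is the union of the exceptional divisor $B_1$ and the blowup $B_2$ of $\P^n$ along $B$.

Put $L_{ij}=\OO(d_{ij})(-e_{ij}B_1)$. On $\mathcal P=\operatorname{Proj}\Sym(\bigoplus_jL_{1j})$, the line bundle $\OO(2)\otimes L_{11}^{-1}$ has direct image $\bigoplus_{i\le j}L_{ij}$. It is generated by the space $\mathcal V$ of symmetric matrices with entries
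\[
a_{ij}=\sum_{|\mu|\le e_{ij}}t^{\,e_{ij}-|\mu|}s^\mu a_{ij,\mu}(x),\qquad \deg a_{ij,\mu}=d_{ij}-e|\mu| .
\]
Write $P_1$, $P_2$, $P'$ for the restrictions of $\mathcal P$ to $B_1$, $B_2$, $B_1\cap B_2$. By Bertini's theorem, a general element of $\mathcal V$ defines a family $\mathcal Y\to\A^1$ that is semistable near $0$. Its central fiber is $Y_1\cup Y_2$ with $Y_i\subset P_i$, and we put $Z=Y_1\cap Y_2\subset P'$. The fibers over $t\ne0$ have type $(d_1,d_2,d_3)$, and evaluation at $t=1$ maps $\mathcal V$ onto $V$.
\end{construction}

When $B$ is a point and $e=1$, the double locus $Z$ is a general conic bundle of type $(e_1,e_2,e_3)$ over $\P^{n-1}$.

\begin{lemma}\label{lGysin}
Let $n\ge3$, let $B$ be a point and $e=1$. Suppose that $(e_1,e_2,e_3)$ is a type as in Definition~\ref{dType}, different from $(d_1,d_2,d_3)$. Then both Gysin maps $H^n(Z)\to H^{n+2}(Y_i)$ vanish on $H(Z)$.
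\end{lemma}

\begin{proof}
For each $i$, some element of $\mathcal V$ restricts on $P_i$ to a section that vanishes to order exactly one along $P'$. For $i=1$, take a term of $a_{11}$ with $|\mu|=e_1-1$. For $i=2$, choose $j$ with $e_j<d_j$, and take a term of $a_{jj}$ with $|\mu|=e_j$ whose coefficient $a_{jj,\mu}$ vanishes simply at $B$.

Let $Z_0\subset P'$ be a general nodal member. Its node $z$ is a general point of $P'$. By the above, $Z_0$ is cut out by an element of $\mathcal V$ whose zero locus in $P_i$ is smooth at $z$. For a general nearby element of $\mathcal V$, the vanishing sphere of $Z$ then lies in a ball in $Y_i$, so it is homologous to zero there.

The kernel of the Gysin map is a local system over a dense Zariski open subset of $\mathcal V$. Since $\mathcal V$ surjects linearly onto the space of equations for $Z$, this kernel is stable under the full monodromy group of $Z$. By Lemma~\ref{lLefschetz} it contains $H(Z)$.
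\end{proof}

\section{Specialization of correspondences to the double locus}\label{sDouble}

\begin{definition}\label{dEven}
Let $X$ be a smooth projective variety of dimension $N$, and let $H\subset H^N(X)$ be a nonzero subspace on which the intersection form is nondegenerate. Let $I(X,H)$ be the set of $\lambda\in\Q$ for which there is an $N$-cycle $\Gamma$, supported on $X\times D$ with $D\subsetneq X$ closed, such that
\[
\int_\Gamma \mathrm{pr}_1^*\alpha\cup \mathrm{pr}_2^*\beta=\lambda\int_X\alpha\cup\beta\qquad\text{for all }\alpha,\beta\in H .
\]
We then say that $\Gamma$ \emph{realizes} $\lambda$. We call $(X,H)$ \emph{even} if $I(X,H)\subset2\Z$.
\end{definition}

By transposition, cycles supported on $D\times X$ give the same set. In particular, if $(X,H)$ is even, then $X$ has no cohomological decomposition of the diagonal.

\begin{proposition}\label{pDouble}
Let $\mathcal X\to(C,0)$ be a projective semistable family of relative dimension $N$, smooth outside $0$, with central fiber $X_1\cup X_2$ and connected double locus $Z$. Let $H_t\subset H^N(X_t)$, $t\neq0$, be a local subsystem and let $H_Z\subset H^{N-1}(Z)$ be a nonzero subspace, both with nondegenerate intersection form. Assume:
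\begin{enumerate}
\item The monodromy around $0$ is trivial on $H_t^\perp$.
\item Both Gysin maps $H^{N-1}(Z)\to H^{N+1}(X_i)$ vanish on $H_Z$.
\end{enumerate}
Then the monodromy around $0$ on $H_t$ is unipotent and nontrivial. Moreover, if after a finite base change there is a family of cycles realizing $\lambda\in I(X_t,H_t)$ on the general fibers, then $\lambda\in I(Z,H_Z)$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{A residue formula.}
Let $\mathcal W$ be any projective semistable family of relative dimension $N$, with central fiber $W_0=\bigcup_{j\ge1} W_j$ and nearby fiber $W$. Let $W^{(k)}$ be the disjoint union of the $(k+1)$-fold intersections of components, and let $E$ run through the components of $W^{(1)}$. Consider the Mayer--Vietoris resolution
\begin{equation}\label{fMV}
\Q_{W^{(0)}}\to\Q_{W^{(1)}}\to\Q_{W^{(2)}}\to\cdots
\end{equation}
of $\Q_{W_0}$. It gives a sheaf $\KK=\Q_{W^{(0)}}/\Q_{W_0}\subset\bigoplus_E\Q_E$ and a map
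\[
\partial\colon H^{N-1}(W_0,\KK)\to H^N(W_0)\to H^N(W).
\]
A class $\xi\in H^{N-1}(W_0,\KK)$ has components $\xi_E\in H^{N-1}(E)$.

Let $\omega$ be the dualizing complex of $W_0$ shifted by $[-2N]$. Dualizing \eqref{fMV} shows that $\HH^k\omega=\Q_{W^{(k)}}$, and that $\tau_{\le1}\omega$ is the shifted dual of the first two terms of \eqref{fMV}. Let $\psi$ be the complex of nearby cycles, so that $H^N(W_0,\psi)=H^N(W)$. The dual of $\Q_{W_0}\to\psi$ is a map $\psi\to\omega$. Through
\[
\HH^1\psi\to\HH^1\omega=\bigoplus_E\Q_E,
\]
a class $\gamma\in H^N(W_0,\tau_{\le1}\psi)$ has residues $\gamma_E\in H^{N-1}(E)$. At a general point of $E$ the Milnor fiber is homotopic to a circle, and $\HH^1\psi\to\Q_E$ is, up to sign, evaluation on this circle. We have
\begin{equation}\label{fResidue}
\int_W\partial\xi\cup\gamma=\sum_E\pm\int_E\xi_E\cup\gamma_E,
\end{equation}
with signs independent of $\xi$ and $\gamma$. Indeed, the left side is the duality pairing of $\partial\xi\in H^N(W_0)$ with the image of $\gamma$ in $H^N(W_0,\tau_{\le1}\omega)$. It depends only on the image of $\partial\xi$ in the hypercohomology of the first two terms of \eqref{fMV}. That image comes from the class $(\xi_E)$ on the second term.

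\medskip

\textbf{Step 2.} \emph{Lifting classes from $Z$.}
For $\mathcal X$ itself we have $\KK=\Q_Z$, $\psi=\tau_{\le1}\psi$ and $\HH^1\psi=\Q_Z$. So \eqref{fResidue} says that the residue $H^N(X_t)\to H^{N-1}(Z)$ is adjoint, up to sign, to $\partial\colon H^{N-1}(Z)\to H^N(X_t)$.

By the Clemens--Schmid sequence \cite{Mo}, the weight $N-1$ part of $H^N(X_1\cup X_2)$ injects into the limit mixed Hodge structure. Hence $\ker\partial$ is the sum of the images of the $H^{N-1}(X_i)$. Dually, the image of the residue is the common kernel of the Gysin maps, and it contains $H_Z$. In particular the limit is not pure, so the monodromy, which is unipotent, is nontrivial.

By (1) and the local invariant cycle theorem, classes in $H_t^\perp$ come from the central fiber. Their residues vanish, so the image of $\partial$ lies in $H_t$. Given $\alpha_0,\beta_0\in H_Z$, we can therefore put $\alpha=\partial\alpha_0\in H_t$ and choose $\beta\in H_t$ with residue $\beta_0$. Then
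\begin{equation}\label{fPairing}
\int_{X_t}\alpha\cup\beta=\pm\int_Z\alpha_0\cup\beta_0 .
\end{equation}

\medskip

\textbf{Step 3.} \emph{The induced correspondence on $Z$.}
We apply semistable reduction to the components of the given family of cycles. After a base change $t=\tau^\nu$, it becomes an integral combination of images of projective semistable families $\mathcal W$ under pairs of $C$-morphisms $p,q\colon\mathcal W\to\mathcal X$, where $q$ is not dominant. Fix one such $\mathcal W$.

For each $W_j$ choose one of $X_1,X_2$ that contains $p(W_j)$. This defines a map of Mayer--Vietoris resolutions. It shows that $p^*\alpha=\partial\xi$ with $\xi_E=\epsilon_E\,p^*\alpha_0$. Here $\epsilon_E\in\{0,\pm1\}$, and $\epsilon_E=0$ unless $p(E)\subset Z$.

By functoriality of nearby cycles, $q^*\beta$ comes from a class $\gamma\in H^N(W_0,\tau_{\le1}\psi)$. Its residue $\gamma_E$ is the image of $\beta_0$ under a map of sheaves $q^{-1}\Q_Z\to\Q_E$. Such a map is determined by its stalk at a general point of $E$, and it is zero unless $q(E)\subset Z$. Suppose $q(E)\subset Z$. Choose local coordinates with $ww'=\tau$ at a general point of $E$, and coordinates $u,v,z_1,\dots,z_{N-1}$ with $uv=t$ at its image. Up to units,
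\[
q^*u=w^{m}w'^{\,m'},\qquad q^*v=w^{\nu-m}w'^{\,\nu-m'}.
\]
So $q$ has degree $m_E=m-m'$ on vanishing circles, and $\gamma_E=\pm m_E\,q^*\beta_0$. Now \eqref{fResidue} gives
\begin{equation}\label{fInduced}
\int_Wp^*\alpha\cup q^*\beta=\sum_E\pm\epsilon_Em_E\int_Ep^*\alpha_0\cup q^*\beta_0,
\end{equation}
where the sum is over those $E$ that both $p$ and $q$ map into $Z$.

The double residue along $E$ of
\[
q^*\Bigl(\frac{du}u\wedge\frac{dv}v\wedge dz_1\wedge\dots\wedge dz_{N-1}\Bigr)
\]
is $\pm\nu m_E\,(q|_E)^*(dz_1\wedge\dots\wedge dz_{N-1})$. It vanishes, because $q$ is not dominant. Thus $m_E\ne0$ implies $q(E)\ne Z$.

Add up the cycles $\sum_E\pm\epsilon_Em_E\,(p,q)_*[E]$ over all $\mathcal W$, with their multiplicities. The result is an $(N-1)$-cycle on $Z\times Z$ that does not dominate the second factor. By \eqref{fPairing} and \eqref{fInduced}, it realizes $\pm\lambda$.
\end{proof}

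\section{Minimality of the dimension: 1st method}\label{sFirst}

We call $(3,1,1)$ and $(4,2,0)$ the \emph{initial types}. Over $\P^2$, the first is the blowup of a cubic threefold along a line. The second, after completing the square in $y_3$, is the blowup of a one-nodal quartic double solid at its node. We use the following results.
\begin{itemize}
\item A very general cubic threefold has no cohomological decomposition of the diagonal. This is proved in \cite{EGFS} by means of the criterion of \cite{V17}; see also \cite[\S2]{V26}.
\item The desingularization of a very general quartic double solid with $k\le7$ nodes has torsion-free integral cohomology and no cohomological decomposition of the diagonal \cite{V15}.
\end{itemize}

\begin{lemma}\label{lStart}
If $Y\to\P^2$ is very general of an initial type, then $(Y,H(Y))$ is even.
\end{lemma}

\begin{proof}
Here $H(Y)=H^3(Y)\ne0$ and $H^*(Y,\Z)$ is torsion-free. Also $H^1(Y)=H^5(Y)=0$, and all integral classes of even degree are algebraic by \cite{V06}.

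Let $\Gamma$, supported on $D\times Y$, realize $\lambda$. It acts on $H^3(Y,\Z)$ by $\lambda$, so $\lambda\in\Z$. The class $\lambda[\Delta_Y]-[\Gamma]$ has no $(3,3)$ K\"unneth component, so it is a sum of products of algebraic classes. Thus $\lambda([\Delta_Y]-[Y\times y])$ is the class of a cycle that does not dominate the first factor.

The same holds with $2$ in place of $\lambda$. Indeed, the divisor $y_1=0$ is a rational surface of degree $2$ over $\P^2$, so $Y$ has a unirational parametrization of degree $2$. If $\lambda$ were odd, $Y$ would have a cohomological decomposition of the diagonal, contrary to the results just quoted.
\end{proof}

\begin{proposition}\label{pEven}
Let $n\ge3$, $d_2>0$ and $d\ge2n+1$. For very general $Y$ of type $(d_1,d_2,d_3)$ over $\P^n$, the Hodge structure $H(Y)$ is nonzero and has only scalar endomorphisms, and $(Y,H(Y))$ is even.
\end{proposition}

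\begin{proof}
Since $d\ge7$ and $d_2>0$, the type is entrywise at least the initial type of the same parity, and it differs from it. If $n=3$, let $(e_1,e_2,e_3)$ be that initial type. If $n\ge4$, obtain $(e_1,e_2,e_3)$ by subtracting $2$ from the last $d_i$ that exceeds the corresponding initial entry. By Lemma~\ref{lStart} or by induction, $(Z,H(Z))$ is even for very general $Z$ of type $(e_1,e_2,e_3)$ over $\P^{n-1}$.

Use Construction~\ref{cDeg} with $B$ a point. By Lemma~\ref{lGysin}, Proposition~\ref{pDouble} applies with $H_t=H(Y_t)$ and $H_Z=H(Z)$. Together with Lemma~\ref{lLefschetz}, this gives the assertions on the Hodge structure.

Suppose that evenness does not hold for very general $Y$. The relative Chow varieties have countably many components. So there are $\lambda\in\Q\setminus2\Z$, a dense open $U\subset V$, and a family of cycles over a finite cover of $U$ that realizes $\lambda$ on every fiber. Choose a very general element of $\mathcal V$. Then $(Z,H(Z))$ is even, and the equation at $t=1$ lies in $U$. Hence the cycles pull back to a finite base change of $\mathcal Y$. Proposition~\ref{pDouble} gives $\lambda\in I(Z,H(Z))$, a contradiction.
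\end{proof}

\begin{theorem}\label{tHodge}
Let $Y$ be as in Proposition~\ref{pEven}, and let $Y'$ be a smooth projective variety stably birational to $Y$. Then $H(Y)$ is isomorphic to a Hodge substructure of $H^{n+1}(Y')$, and $\dim Y'\ge n+1$.
\end{theorem}

\begin{proof}
Stably birational varieties become isomorphic in the category of correspondences modulo those that do not dominate the source; compare \cite[\S3]{V26}. So there are
\[
\Gamma\in\CH_{\dim Y}(Y\times Y'),\qquad \Gamma'\in\CH_{\dim Y'}(Y'\times Y)
\]
such that $\Delta_Y-\Gamma'\circ\Gamma$ is supported on $D\times Y$ for some $D\subsetneq Y$. The map $\Gamma^*\Gamma'^*$, followed by orthogonal projection, acts on $H(Y)$ by a scalar $\mu$. Then $1-\mu\in I(Y,H(Y))$, so $\mu$ is an odd integer. In particular $\Gamma'^*\colon H(Y)\to H^{n+1}(Y')$ is injective.

If $\dim Y'\le n$, then $\Gamma'$ does not dominate $Y$. So $\Gamma'\circ\Gamma$ is supported on $Y\times D'$ for some $D'\subsetneq Y$. This gives $\mu\in I(Y,H(Y))\subset 2\Z$, which is impossible.
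\end{proof}

This proves Theorem~\ref{tMain} a), and also c) for $d\ge2n+1$.

\section{Recovering the conic bundle from its Hodge structure}\label{sTorelli}

In this Section $n\ge3$, $d\ge2n+1$ and $d_3>0$, so $L$ is ample. Put $M=K_P\otimes L^2$. Then
\begin{equation}\label{fM}
H^0(P,M)=\bigoplus_i y_i\,\C[x]_{(d+d_i)/2-n-1}.
\end{equation}
The degrees on the right are nonnegative, so $M$ is globally generated.

Let $Y_F$ be smooth. By \cite[\S10]{BC}, the pieces of $H(Y_F)$ of Hodge types $(n,1)$ and $(n-1,2)$ are the quotients of $H^0(M)$ and $H^0(M\otimes L)$ by the Jacobian ideal of $F$. The derivative of the period map in a direction $G\in V$ maps the first piece to the second by multiplication with $G$, up to a nonzero constant.

\begin{proposition}\label{pInf}
If this multiplication map is zero, then $G$ is tangent to the orbit of $F$ under $\operatorname{Aut}(P,L)$.
\end{proposition}

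\begin{proof}
Let $\Sigma$ be the bundle of differential operators of order at most one on $L$. It is an extension of $T_P$ by $\OO$. Applying operators to $F$ gives a surjection $\Sigma\to L$, and the image of $H^0(\Sigma)$ is the tangent space to the orbit. The associated Koszul complex is exact and has terms $\Lambda^j\Sigma\otimes L^{1-j}$. We claim that
\begin{equation}\label{fVanish}
H^{j-1}(\Lambda^j\Sigma\otimes L^{1-j})=0\qquad(2\le j\le n+2).
\end{equation}

For $j\ge4$, the bundle $K_P\otimes L^{j-1}$ is ample. The claim then follows from Serre duality and Bott vanishing on the toric variety $P$.

For $j=2,3$, put $\EE=\OO(1,0)^{n+1}\oplus\bigoplus_i\OO(-d_i/2,1)$. The Euler sequence gives $\Sigma=\EE/\OO$, hence a resolution
\[
0\to\OO\to\EE\to\dots\to\Lambda^j\EE\to\Lambda^j\Sigma\to0 .
\]
No line bundle on $P$ has $H^1$, and those of fiber degree $-1$ or $-2$ are acyclic. This settles $j=2$.

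For $j=3$, all line bundles in the twisted resolution have negative fiber degree. They have cohomology only in degrees $2$ and $n+2$. Their $H^2$ is spanned by the monomials $x^\mu y^{-\rho}$ with all $\mu_i\geq 0$ and $\rho_i\ge1$. The summands of $\Lambda^3\EE\otimes L^{-2}$ of fiber degree at most $-3$ are $\OO(3,-4)$ and $\OO(2-d_i/2,-3)$. They have no such monomials, since $d\ge7$. It remains to see, for $n=3$, that $H^5(L^{-2})\to H^5(\EE\otimes L^{-2})$ is injective. Its dual is surjective because every monomial in \eqref{fM} is divisible by a variable. This proves \eqref{fVanish}.

The connecting maps of the Koszul complex therefore give an injection
\[
\delta\colon V/H^0(\Sigma)F\hookrightarrow H^{n+2}(K_P^{-1}\otimes L^{-n-2})=H^0(M^2\otimes L^{n-2})^\vee .
\]
They commute with multiplication by sections of $M$. By hypothesis, $G\cdot H^0(M)$ lies in the image of $H^0(\Sigma\otimes M)$. So $\delta(G)$ vanishes on $H^0(M)\cdot H^0(M\otimes L^{n-2})$. By \eqref{fM}, every monomial in $H^0(M^2\otimes L^{n-2})$ is such a product. Hence $\delta(G)=0$.
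\end{proof}

\begin{corollary}\label{cCountable}
Up to isomorphism, a very general $Y$ is stably birational to at most countably many smooth conic bundles of its type.
\end{corollary}

\begin{proof}
Let $Y'$ be one of them. The Hodge structure $H(Y)$ is simple. It has rank at least $2$, since it carries nontrivial unipotent monodromy. The complement of $H(Y')$ in $H^{n+1}(Y')$ consists of algebraic classes. So Theorem~\ref{tHodge} gives $H(Y)\cong H(Y')$.

Only countably many points of the period domain define this rational Hodge structure. By Proposition~\ref{pInf}, the fibers of the local period maps are locally orbits.
\end{proof}

For the rest of this Section the type is $(2m+1,1,1)$, so that $m\ge n-1\ge2$. Put
\[
b=2m+1,\qquad a=b-n;\qquad\text{then } m\le a\le2m-2 .
\]
Setting $(y_1,y_2,y_3)=(1,y,z)$, we view
\[
F=f+2gy+2hz+l_1y^2+2l_2yz+l_3z^2
\]
as an element of degree $b$ in $S=A[y,z]$. Here $A=\C[x_0,\dots,x_n]$, and $y,z$ have weight $m$. Let $J\subset S$ be the ideal of partial derivatives of $F$, and let $R=S/J$. It has $n+1$ relations of degree $2m$ and two of degree $m+1$.

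The spaces $H^0(M)$, $V$, $H^0(M\otimes L)$ become $S_a$, $S_b$, $S_{a+b}$, and the two Jacobian ideals agree in these degrees. So the derivative of the period map gives the product
\begin{equation}\label{fProduct}
R_a\times R_b\to R_{a+b}.
\end{equation}
The group $\mathbf G$ of graded automorphisms of $S$ acts by automorphisms of the bundle $P\to\P^n$. The tangent space to $\mathbf G\cdot F$ is $J_b$.

If $Y_F$ is smooth, then $F$ has an isolated critical point. Indeed, a critical point with $x\ne0$ is a singular point of $Y_F$. A nonzero critical point with $x=0$ can be moved to $(y,z)=(1,0)$. Then $l_1=0$, and $Y_F$ is singular where $y_1=y_3=g=l_2=0$. So $R$ is an Artinian complete intersection. Its Hilbert function does not depend on $F$, and its socle degree is $\sigma=(n+1)(2m-1)+2$. Since $n\ge3$,
\begin{equation}\label{fBound}
a+b\le\sigma-4m+1 .
\end{equation}
Call $F$ \emph{good} if $Y_F$ is smooth and $l_1,l_2,l_3$ are linearly independent. This is a nonempty, open, $\mathbf G$-invariant condition.

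\begin{lemma}\label{lSym}
Let $F$ be good and let $i\ge1$.
\begin{enumerate}
\item If $r\in R_j$ satisfies $A_ir=0$ and $i+j\le\sigma-m$, then $r=0$.
\item Let $i\le j$ and $i+j\le a+b$. Let $\varphi$ be a linear map from $A_i$, or from $R_i$, to $R_j$ with $u\varphi(v)=v\varphi(u)$ for all $u,v$. Then $\varphi$ is multiplication by a unique element of $R_{j-i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $F$ is good, $R/A_1R=\C[y,z]/(y,z)^2$. So $1,y,z$ generate $R$ over $A$, and the ideal $\mathfrak a=A_iR$ contains everything of degree at least $m+i$. Gorenstein duality now gives (1).

For (2), suppose first that $\varphi$ is defined on $A_i$. The variables and the relations of $R$ have degrees at most $m$ and $2m$, respectively. So $\Tor^R_2(\C,\C)$ lives in degrees at most $2m$. Filtering $R/\mathfrak a$ by degree, we find that $\Tor_2^R(R/\mathfrak a,\C)$ lives in degrees at most $3m+i-1$. The kernel of $R\otimes A_i\to\mathfrak a$ is therefore generated in degrees at most $3m+i-1$.

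Let $\sum r_k\otimes u_k$ be such a generator. Then $\sum r_k\varphi(u_k)$ has degree at most $3m+j-1$. By the symmetry of $\varphi$ it is killed by $A_i$, so it vanishes by (1) and \eqref{fBound}. Thus $\varphi$ extends to an $R$-linear map $\mathfrak a\to R$. As $R$ is self-injective, this map is multiplication by an element $r$, which is unique by (1).

If $\varphi$ is defined on $R_i$, apply this to its restriction to $A_i$. For $v\in R_i$, the element $\varphi(v)-rv$ is killed by $A_i$, so it is zero.
\end{proof}

\begin{proposition}\label{pVariational}
Let $F,F'$ be good. If their products \eqref{fProduct} are isomorphic as bilinear maps, then $F'\in\mathbf G\cdot F$.
\end{proposition}

\begin{proof}
Let $\phi_a,\phi_b,\phi_{a+b}$ be the given isomorphisms onto the pieces of $R'=S/J'$.

\medskip

\textbf{Step 1.} \emph{Recovering the base.}
By Lemma~\ref{lSym}, for $i<j$ and $i+j\le a+b$, the product $R_i\times R_j\to R_{i+j}$ functorially determines $R_{j-i}\times R_i\to R_j$. The Euclidean algorithm thus gives an isomorphism between the products $R_k\times R_k\to R_{2k}$ and $R'_k\times R'_k\to R'_{2k}$, where $k=\gcd(a,b)$. Its two components $R_k\to R'_k$ are proportional, by Lemma~\ref{lSym} with $i=j$.

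Since $k$ is a proper divisor of $2m+1$, we have $k<m$, and so $R_k=A_k$. In degrees below $2m$, the ideal $J$ consists of $A$-linear combinations of $F_y$ and $F_z$. No nonzero combination lies in $A$, because $l_1l_3\ne l_2^2$. So $A_{2k}$ injects into $R_{2k}$. The kernel of $\Sym^2R_k\to R_{2k}$ is therefore the space of quadrics through the $k$-th Veronese variety, and likewise for $R'$. Hence $R_k\to R'_k$ is induced by a linear substitution of the $x_i$.

Changing coordinates in $F'$, we may assume that this substitution is the identity. Now retrace the Euclidean algorithm, using $A_iA_j=A_{i+j}$. After rescaling the three given maps, we get $\phi_a(u)=u$ for $u\in A_a$ and $\phi_b(u)=u$ for $u\in A_b$.

\medskip

\textbf{Step 2.} \emph{Recovering the fiber coordinates.}
We claim that for each $r\in S_m=R_m$ there is a unique $\theta(r)\in S_m=R'_m$ with
\[
\phi_a(ur)=u\,\theta(r)\qquad(u\in A_{a-m}).
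\]
This is clear if $a=m$. Otherwise, for $u,u'\in A_{a-m}$ and $v\in A_{b-a+m}$,
\[
vu\,\phi_a(u'r)=\phi_{a+b}(vuu'r)=vu'\phi_a(ur).
\]
By Lemma~\ref{lSym} (1) we can cancel $v$, and Lemma~\ref{lSym} (2) gives the claim. The map $\theta$ is linear, injective, and the identity on $A_m$. So it extends to an element of $\mathbf G$ that fixes the $x_i$.

\medskip

\textbf{Step 3.} \emph{Recovering the equation.}
Let $w\in S_b$ and $v\in A_a$ be monomials. Suppose first that $w=ur$ with $u\in A_{m+1}$ and $r\in S_m$. Write $vu=u'v'$ with $u'\in A_{a-m}$ and $v'\in A_b$. Then
\[
v\,\phi_b(w)=\phi_{a+b}(vw)=\phi_a(u'r)\phi_b(v')=v\,\theta(w).
\]
So $\phi_b(w)=\theta(w)$ in $R'$, by Lemma~\ref{lSym} (1). Otherwise $w=x_irr'$ with $r,r'\in\{y,z\}$. Write $vx_i=u'u$ with $u'\in A_{a-m}$ and $u\in A_{m+1}$. Then $v\,\phi_b(w)=\phi_a(u'r)\phi_b(ur')=v\,\theta(w)$, with the same conclusion.

Therefore $\theta(J_b)=J'_b$. Replacing $F$ by $\theta(F)$, we may assume $J_b=J'_b$. We finish with the Mather-type argument of \cite{Do}. Remove finitely many points, other than $F$ and $F'$, from the line joining $F$ and $F'$. At each remaining point the tangent space to the $\mathbf G$-orbit is $J_b$. It contains $F'-F$ by Euler's relation. This connected curve is thus tangent to orbits of constant dimension, so it lies in one orbit.
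\end{proof}

\begin{theorem}\label{tTorelli}
Let $n\ge3$ and $m\ge n-1$. Let $Y_F\to\P^n$ be very general of type $(2m+1,1,1)$, and let $Y_{F'}$ be smooth of the same type and stably birational to $Y_F$. Then $F'\in\mathbf G\cdot F$.
\end{theorem}

\begin{proof}
As in Corollary~\ref{cCountable}, there is an isomorphism of Hodge structures $\gamma\colon H(Y_F)\to H(Y_{F'})$. By \cite{CDK}, all such triples $(F,F',\gamma)$ are parametrized by countably many algebraic varieties $T$. After stratifying, we may assume that each $T$ is smooth, and that $F'$ is good either everywhere or nowhere on $T$. We may also assume that the first projection $T\to V$ is either not dominant or a submersion. Our $F$ is very general, so our triple lies on a $T$ of the second kind.

Let $(G,G')$ be the image in $V\times V$ of a tangent vector to $T$. The derivatives of the period maps in the directions $G$ and $G'$ correspond under $\gamma$. By Proposition~\ref{pInf}, we have $G\in J_b$ if and only if $G'\in J'_b$. So $G\mapsto G'$ defines an injection $R_b\to R'_b$, which is bijective because the dimensions agree. Together with $\gamma$, it identifies the products \eqref{fProduct}.

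Its surjectivity also shows that the $\mathbf G$-translates of the second projection of $T$ are dense in $V$. Hence $F'$ is good, and Proposition~\ref{pVariational} applies.
\end{proof}

This completes the proof of Theorem~\ref{tMain} b). The first Theorem of the Introduction is the case $n=m=3$ of Theorems~\ref{tHodge} and~\ref{tTorelli}.

\section{Minimality of the dimension: 2nd method}\label{sSecond}

We now keep the type fixed and let $n$ grow. We use two results.

The first is the motivic volume \cite{NS}, \cite{NO}. It is a homomorphism from the free abelian group on stable birational classes over the field of Puiseux series to the same group over $\C$. It sends the generic fiber of a proper semistable family to the alternating sum of the strata of the central fiber.

The second is a theorem of Karpenko and Merkurjev \cite{KM}. Let $Q$ be an anisotropic quadric over a field $K$ of characteristic zero, whose form has Witt index $1$ over $K(Q)$. Let $W$ be a complete $K$-variety with a $K(Q)$-point, all of whose closed points have even degree. Then $\dim W\ge\dim Q$.

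Assume $d_2>0$, and that we are in one of the two cases
\begin{equation}\label{fCases}
e=3,\ d_1\ge7,\ n\ge5;\qquad\qquad e=2,\ d_1\ge5,\ n\ge7 .
\end{equation}
Put $c=\lceil(n+1)/e\rceil$ and $r=n-c$. Then $r\ge3$ and $2\le c\le r+2$, so $c+3\le2^r$. Apply Construction~\ref{cDeg} with $(e_1,e_2,e_3)=(2,0,0)$. Take the coefficients of all $s_k$ and $a_{ij,\mu}$ algebraically independent over $\Q$. The variety $B$ has dimension $r$ and effective canonical class, so it is not uniruled.

Over the chart $x_0=1$ of $B$, the divisor $B_1$ has fiber coordinates $(s_1:\dots:s_c:t)$. The equation of $Y_1$ is a quadratic form $\Phi$ in the $c+3$ variables
\[
y_1s_1,\ \dots,\ y_1s_c,\ y_1t,\ y_2,\ y_3 .
\]
Its entries are restrictions to $B$ of generic forms. The diagonal entries have degrees $d_1-2e$ ($c$ times), $d_1$, $d_2$, $d_3$, all positive except possibly the last. So the generic fiber of $Y_1\to B$ is birational to the quadric $Q=\{\Phi=0\}$, which has dimension $c+1$ over $K=\C(B)$.

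\begin{lemma}\label{lWitt}
The form $\Phi$ is anisotropic over $K$ and has Witt index $1$ over $K(Q)$.
\end{lemma}

\begin{proof}
Specialize $B\cap\{x_0=1\}$ to a variety $B_0\cong\A^r$ given by equations $x_j=x_{j'}x_{j''}$ for $r<j\le n$, where $1\le j',j''<j$. Since $c+2\le\min(n,2^r-1)$, we can arrange that $x_1,\dots,x_{c+2}$ restrict to distinct nonconstant squarefree monomials in $x_1,\dots,x_r$. For this, list such monomials by increasing degree. At the same time we can specialize $\Phi$ to either of the forms
\[
\Phi_1=\langle x_1,\dots,x_{c+2},1\rangle,\qquad \Phi_2=\langle x_1,\dots,x_{c+1},1,1\rangle .
\]
The families of bases and of quadrics are smooth over the parameter space at the generic points of these special fibers. A place realizing the specialization of the coefficients therefore extends to the function fields. Totally isotropic subspaces specialize along a place, so the Witt index cannot decrease.

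The form $\Phi_1$ is a subform of the anisotropic Pfister form $\bigotimes_{i=1}^r\langle1,x_i\rangle$. Hence $\Phi$ is anisotropic. The form $\Phi_2$ is the sum of a hyperbolic plane and an anisotropic form. Its quadric is rational, so its Witt index over the function field of that quadric is still $1$. Hence $\Phi$ has Witt index at most $1$, and so exactly $1$, over $K(Q)$.
\end{proof}

\begin{theorem}\label{tLarge}
In the cases \eqref{fCases}, a very general conic bundle of type $(d_1,d_2,d_3)$ over $\P^n$ is not stably birational to a variety of dimension at most $n$.
\end{theorem}

\begin{proof}
The equation of the generic fiber of $\mathcal Y$ has coefficients that are algebraically independent over $\Q$, since this holds at $t=1$. The assertion is unaffected by extensions of algebraically closed fields. So it suffices to prove it for this generic fiber over the field of Puiseux series.

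Suppose it is stably birational to a variety of dimension at most $n$. Take a semistable model of that variety and compare motivic volumes. We find that $[Y_1]+[Y_2]-[Z]$ is a combination of classes of varieties of dimension at most $n$. As $\dim Z=n$, the component $Y_1$ is stably birational to a variety $W_1$ of dimension at most $n$.

Since $B$ is not uniruled, the resulting dominant map $W_1\times\P^k\dashrightarrow B$ factors through $W_1$. Let $W$ be a smooth projective model over $K$ of the generic fiber of $W_1\dashrightarrow B$. Then $W$ is stably birational to $Q$ over $K$, and $\dim W\le n-r=c$.

In particular there are rational maps in both directions between $W$ and $Q$. So $W$ has a $K(Q)$-point. Its closed points have even degree, by the Lang--Nishimura lemma and Springer's theorem. By Lemma~\ref{lWitt} and \cite{KM}, we get $\dim W\ge\dim Q=c+1$, a contradiction.
\end{proof}

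\begin{proof}[End of the proof of Theorem~\ref{tMain} c)]
By Theorem~\ref{tHodge}, we may assume $d\le2n$. If $d\ge13$, then $n\ge7$ and $d_1\ge5$. If $d_1\ge7$, then $d\ge9$ and $n\ge5$. In both cases Theorem~\ref{tLarge} applies.
\end{proof}

\begin{thebibliography}{ABBP}

\bibitem[AO]{AO} H. Abban and T. Okada, \emph{Stable rationality of higher dimensional conic bundles}, \'Epijournal G\'eom. Alg\'ebrique \textbf{2} (2018); arXiv:1612.04206.

\bibitem[AM]{AM} M. Artin and D. Mumford, \emph{Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. \textbf{25} (1972), 75--95.

\bibitem[ABBP]{ABBP} A. Auel, C. B\"ohning, H.-C. Graf von Bothmer and A. Pirutka, \emph{Conic bundles with nontrivial unramified Brauer group over threefolds}, arXiv:1610.04995.

\bibitem[BC]{BC} V. Batyrev and D. Cox, \emph{On the Hodge structure of projective hypersurfaces in toric varieties}, Duke Math. J. \textbf{75} (1994), 293--338.

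\bibitem[CDK]{CDK} E. Cattani, P. Deligne and A. Kaplan, \emph{On the locus of Hodge classes}, J. Amer. Math. Soc. \textbf{8} (1995), 483--506.

\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem[Do]{Do} R. Donagi, \emph{Generic Torelli for projective hypersurfaces}, Compositio Math. \textbf{50} (1983), 325--353.

\bibitem[DT]{DT} R. Donagi and L. Tu, \emph{Generic Torelli for weighted hypersurfaces}, Math. Ann. \textbf{276} (1987), 399--413.

\bibitem[EGFS]{EGFS} P. Engel, O. de Gaay Fortman and S. Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem[HKT]{HKT} B. Hassett, A. Kresch and Yu. Tschinkel, \emph{Stable rationality and conic bundles}, Math. Ann. \textbf{365} (2016), 1201--1217.

\bibitem[HPT]{HPT} B. Hassett, A. Pirutka and Yu. Tschinkel, \emph{Stable rationality of quadric surface bundles over surfaces}, Acta Math. \textbf{220} (2018), 341--365.

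\bibitem[Ho]{Ho} J. Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem[KM]{KM} N. Karpenko and A. Merkurjev, \emph{Essential dimension of quadrics}, Invent. Math. \textbf{153} (2003), 361--372.

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. \textbf{8} (1995), 241--249.

\bibitem[Mo]{Mo} D. Morrison, \emph{The Clemens--Schmid exact sequence and applications}, in: Topics in transcendental algebraic geometry, Ann. of Math. Stud. \textbf{106} (1984), 101--119.

\bibitem[NO]{NO} J. Nicaise and J. C. Ottem, \emph{Tropical degenerations and stable rationality}, Duke Math. J. \textbf{171} (2022), 3023--3075.

\bibitem[NS]{NS} J. Nicaise and E. Shinder, \emph{The motivic nearby fiber and degeneration of stable rationality}, Invent. Math. \textbf{217} (2019), 377--413.

\bibitem[Ot]{Ot} J. C. Ottem, \emph{A remark on cohomological and Chow decompositions of the diagonal}, arXiv:2611.31152.

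\bibitem[PS]{PS} N. Pavic and S. Schreieder, \emph{The diagonal of quartic fivefolds}, Algebr. Geom. \textbf{10} (2023), 754--778.

\bibitem[Sa]{Sa} T. Saito, \emph{Weight spectral sequences and independence of $\ell$}, J. Inst. Math. Jussieu \textbf{2} (2003), 583--634.

\bibitem[Sch]{Sch} S. Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. \textbf{32} (2019), 1171--1199.

\bibitem[Sh]{Sh} E. Shinder, \emph{Variation of stable birational types of hypersurfaces}, with an appendix by C. Voisin, arXiv:1903.02111.

\bibitem[V06]{V06} C. Voisin, \emph{On integral Hodge classes on uniruled or Calabi--Yau threefolds}, Adv. Stud. Pure Math. \textbf{45} (2006), 43--73.

\bibitem[V15]{V15} C. Voisin, \emph{Unirational threefolds with no universal codimension $2$ cycle}, Invent. Math. \textbf{201} (2015), 207--237.

\bibitem[V17]{V17} C. Voisin, \emph{On the universal $\CH_0$ group of cubic hypersurfaces}, J. Eur. Math. Soc. \textbf{19} (2017), 1619--1653.

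\bibitem[V26]{V26} C. Voisin, \emph{On the stable birational type of Fano threefolds}, arXiv:2611.14417.

\end{thebibliography}

\end{document}
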